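\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\z}{\bar z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Dimension bounds for free boundary minimal surfaces]
{Dimension bounds for free boundary minimal surfaces of any topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a branched minimal surface with free boundary in a Euclidean ball of any dimension lies in a linear subspace of dimension at most $2+C\beta$, where $\beta$ is its first Betti number and $C$ is an absolute constant. The same bound holds for the multiplicity of the Steklov eigenvalue $1$. This extends to all topological types the theorem of A. Fraser and R. Schoen that a free boundary minimal disk is flat. We also construct examples which span more than $\sqrt{2\beta}$ dimensions.
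\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask how many dimensions a free boundary minimal surface in the Euclidean unit ball $B^n$ can span. Fraser and Schoen \cite{FS1} proved that for a disk the answer is two, whatever the value of $n$. We show that for a compact surface with first Betti number $\beta$ the answer is at most $2+C\beta$, where $C$ is an absolute constant. The surface may be nonorientable, branched and self-intersecting, and nothing is assumed about its area or index. Thus for each topological type, no new examples appear once $n$ exceeds $2+C\beta$.

The coordinate functions are Steklov eigenfunctions with eigenvalue $1$, and we prove the bound for the whole eigenspace. Some growth in $\beta$ is necessary: for infinitely many $\beta$ we construct surfaces spanning more than $\sqrt{2\beta}$ dimensions. We do not determine the exact order between $\sqrt\beta$ and $\beta$, and our constant $C$ is not explicit. We also leave open the case of curved space forms, which \cite{FS1} covers for disks.

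The theorem on disks is due to Nitsche \cite{Ni} when $n=3$. Recent extensions concern other boundary conditions and domains; see \cite{GZ} and \cite{Ba}. Chodosh and Gianocca \cite{CG} and Parise and Zhu \cite{PZ} have shown that the critical catenoid is the only embedded annulus in $B^3$. Immersed annuli, on the other hand, form infinite families in $B^3$ and $B^4$ \cite{FHM}, \cite{FSa}. For $\beta>0$ the dimension bounds known to us come from the multiplicity estimates of \cite{FS2}, \cite{Ja} and \cite{KKP}. These grow with the number of Steklov eigenvalues below $1$, which the topology does not control.

Our proof uses the quartic differential of \cite{FS1}, although it no longer vanishes. The main observation is that if $s$ is arclength on the boundary, then $e^{is}$ extends to a holomorphic map from a collar of definite width into the unit disk. The extension solves the linear form of the bicycle equation (see \cite{BLPT}) along the null curve of the surface. A classical Moutard transformation then turns eigenfunctions into solutions of a Dirichlet problem which obeys the maximum principle. (Related ideas appear in \cite{MR} for branched covers of the sphere, and a different passage to a Dirichlet problem is used in \cite{PZ}.) This gives estimates independent of the area. To make them independent of the conformal structure we study long strips, on which the quartic differential is almost constant.

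Closed minimal surfaces in spheres satisfy no such bound, since minimal two-spheres already span arbitrarily many dimensions (Calabi \cite{Ca}). The contrast between the two problems found in \cite{FS1} for disks therefore persists for every topological type.

\section{Dimension bounds}

Let $\Sigma$ be a compact connected Riemannian surface with nonempty boundary and outward conormal $\nu$, and let $\beta=1-\chi(\Sigma)$. A \emph{free boundary branched minimal immersion} $u:\Sigma\to B^n$ is a nonconstant, smooth, weakly conformal harmonic map with $|u|=1$ and $\p_\nu u=\lambda u$ on $\p\Sigma$ for some function $\lambda$. By the maximum principle, $|u|<1$ in the interior and $\lambda>0$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the image of every free boundary branched minimal immersion $u:\Sigma\to B^n$ lies in a linear subspace of dimension at most $2+C\beta$.
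\end{theorem}

Applied to the coordinate functions, the following stronger statement gives Theorem \ref{main}.

\begin{theorem}\label{mult}
For $u$ as above, the space
\[
E=\{\phi\in C^\infty(\Sigma):\ \Delta\phi=0,\quad \p_\nu\phi=\lambda\phi\text{ on }\p\Sigma\}
\]
has dimension at most $2+C\beta$.
\end{theorem}

The space $E$ is conformally invariant. The orientation cover of a nonorientable $\Sigma$ has first Betti number $2\beta-1$, so we assume that $\Sigma$ is a Riemann surface. We divide the proof into five parts.

\subsection{Extension of the boundary arclength}

Let $D$ be the unit disk with coordinate $z=x+iy$, let $D^+=D\cap\{y\ge0\}$, and let $I=(-1,1)$. We consider $u$ on $D^+$, with $I$ corresponding to the boundary. The dot product is complex bilinear. We write $A\ls B$ if $A\le CB$ with $C$ independent of $u$ and $n$. Estimates on $D$, $D^+$ or $I$ are meant on each smaller concentric set. Estimates \emph{in the interior} are meant on each compact subset of $D^+\setminus I$. Constants, and the small exponents $\alpha>0$, may depend on that set and may change from line to line.

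We use three standard facts. Here $G$ is holomorphic with values in some $\mathbb C^k$. The constants do not depend on $k$, since only the subharmonicity of $\log|G|$ is used.
\begin{enumerate}
\item[(A)] If $|G|\ls M|y|^{-C}$ on $D$, then $|G|\ls M$, by the mean value inequality.
\item[(B)] Let $L$ be subharmonic on $D^+$ with boundary values $L\le0$ on $I$. If $L\ls M\log(2/y)$, then $L\ls My$, by the Poisson formula. In particular, if $|\n L|\ls1/y$ then $L\ls1$. Indeed we may then take $M=1+\max(L(i/2),0)$, and the inequality $L(i/2)-C\log(2/y)\le L(iy)\le CMy$ with $y$ small bounds $M$.
\item[(C)] If $|G|\ls M$ on $D$ or $D^+$, and $|G|\ls\eps M$ on a fixed segment (which may lie in $I$), then $|G|\ls\eps^\alpha M$ on $D$, respectively in the interior. This is the two constants theorem.
\end{enumerate}

Put $\Phi=2u_z$, $\theta=1-|u|^2$ and $m=\theta(i/2)$. Then $\Phi$ is holomorphic, $\Phi\cdot\Phi=0$ and $\Delta\theta=-2|\Phi|^2$. Given $z_0$, choose a unit vector $e$ with $u(z_0)\cdot e=|u(z_0)|$. The function $2(1-u\cdot e)=\theta+|u-e|^2$ is positive and harmonic, and is at most $2\theta(z_0)$ at $z_0$. Harnack's inequality and the Poisson representation give $\theta\asymp m$ in the interior, and for $k\le2$
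\begin{equation}\label{harnack}
y^k|\n^k\theta|\ls\theta,\qquad y^{k+1}|\Phi^{(k)}|\ls\sqrt\theta,\qquad
\theta\ls my^{-C},\qquad \int_{-1/4}^{1/4}\theta\,dx\ls m .
\end{equation}
Since $\theta$ is superharmonic, we also have $\lambda=\theta_y/2\gtrsim m$ on $I$.

On $I$ write $u_x=\lambda T$ and $T'=\lambda(\kappa-u)$. Here $T$ is a unit vector, and $u,T,\kappa$ are mutually orthogonal. Then
\begin{equation}\label{bdry}
\Phi=\lambda(T+iu),\qquad \Phi'=b\Phi+\lambda^2\kappa,\qquad\text{where } b=\lambda'/\lambda+i\lambda .
\end{equation}
The quartic differential of \cite{FS1} is, up to a constant, $q\,dz^4$ with $q=\Phi'\cdot\Phi'$. On $I$ we have $q=\lambda^4|\kappa|^2\ge0$. So $q$ extends to $D$ by reflection, and $|q|\ls1$ by (A).

Define holomorphic maps $f:D^+\to\mathbb C$ and $X:D^+\to\mathbb C^n$ by the linear system
\[
f'=X\cdot\Phi,\qquad X'=f\Phi,\qquad f(0)=1,\quad X(0)=u(0).
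\]
By \eqref{bdry} the solution on $I$ is $f=e^{is}$, $X=fu$, where $s=\int_0^x\lambda$. Thus $f$ is independent of the coordinate, up to a constant factor of modulus one. Applying (B) to $\log|(f,X)|-\log\sqrt2$ gives $|f|+|X|\ls1$. Put
\[
\Theta=1-|f|^2 .
\]

\begin{lemma}\label{compare}
If $q\le\delta^2\le1$ on all of $I$, then $|\Theta-\theta|\ls\delta^\alpha\theta$ in the interior.
\end{lemma}

\begin{proof}
The functions $Y=X-fu$ and $W=e^\theta(\theta-\Theta)$ vanish on $I$. Since $\theta_z=-u\cdot\Phi$,
\begin{equation}\label{YW}
\begin{gathered}
Y_z=\tfrac12f\Phi-f'u,\qquad Y_{\z}=-\tfrac12f\bar\Phi,\\
f'=Y\cdot\Phi-f\theta_z,\qquad W_z=e^\theta(\bar f\,Y\cdot\Phi+\theta\theta_z).
\end{gathered}
\end{equation}
We estimate $\n W$ in the interior in two ways.

First, $|\Delta Y|=2|f'||\Phi|\ls-\Delta\theta$. On a slightly smaller half disk write $Y=Y_1+Y_2$, where $Y_1$ is harmonic and $Y_2$ has zero boundary values. The maximum principle gives $|Y_2|\ls\theta$, and then \eqref{harnack} gives $|\n Y_2|\ls\theta/y$. Hence $|\n Y_1|\ls\sqrt m\,y^{-C}$. By odd reflection and (A), $|\n Y_1|\ls\sqrt m$. It follows that $|Y|\ls\sqrt m$ and $|f'|\ls m$ in the interior.

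Let $f_0=f(i/2)$ and $G=2i\,\p_z\im(\bar f_0Y_1)$. Then $G$ is holomorphic across $I$, real on $I$, and $|G|\ls\sqrt m$. By \eqref{YW}, $G=|f_0|^2\Phi+O(m)$ in the interior, so $G\cdot G=O(m^{3/2})$ there. By (C), $|G|^2=G\cdot G\ls m^{1+\alpha}$ on $I$, and by (C) again $|G|\ls m^{1/2+\alpha}$. Since also $|\Phi|\ls\sqrt m$, we get $|f||\Phi|\ls m^{1/2+\alpha}$ in the interior. Therefore
\begin{equation}\label{W1}
|\n W|\ls m^{1+\alpha}.
\end{equation}

Second, we claim that
\begin{equation}\label{W2}
|\n W|\ls(\delta/m)^\alpha .
\end{equation}
We may assume $\delta\le m$. On $I$ put $Z=f(u+iT)$. Then $\Phi=f'\bar Z$ and $Z'=i\lambda f\kappa$, so $|Z'|=\sqrt q/\lambda\ls\delta/m$. Let $F$ be the primitive of $\Phi$ with $F(0)=\bar Z(0)$, so that $\re F=u$. Since $(F-f\bar Z)'=-f\bar Z'$, we have $|F-f\bar Z(0)|\ls\delta/m$ on $I$. By (B), $|F|\ls1$ on $D^+$. By (C), $F-f\bar Z(0)$ and its derivative are $O((\delta/m)^\alpha)$ in the interior. As $\theta-\Theta=|\re(f\bar Z(0))|^2-|\re F|^2$, the claim follows.

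A weighted geometric mean of \eqref{W1} and \eqref{W2} gives $|\n W|\ls m\delta^\alpha$ in the interior. Apply this to the half disk with center $x$ and radius $2y$, where $|x|,y\le1/4$. Rescaling replaces $\delta$ by $4y^2\delta$, so
\[
|\n W(x+iy)|\ls\theta(x+iy)\,\delta^\alpha y^{2\alpha-1}.
\]
Integrating and using \eqref{harnack}, we obtain $\int_{-1/4}^{1/4}|W(x+i/4)|\,dx\ls m\delta^\alpha$. Together with the interior gradient bound, this proves the lemma.
\end{proof}

Since $|q|\ls1$, the same rescaling gives an absolute constant $a\in(0,1/100)$ such that, for every $u$,
\begin{equation}\label{collar}
\theta/2\le\Theta\le2\theta\qquad\text{for }|x|\le1/2,\quad 0\le y\le8a .
\end{equation}
In particular $|f|<1$ at the points of this set with $y>0$.

\subsection{A bound for the boundary density}

\begin{lemma}\label{density}
For each $\delta>0$ there is $\Lambda$ such that $q(0)\ge\delta$ implies $\lambda(0)\le\Lambda$.
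\end{lemma}

\begin{proof}
Here constants may depend on $\delta$. Pass to the coordinate $\int q^{1/4}dz$ on a small disk and rescale. We may then assume that $q\equiv\eps^2$ with $\eps=\eps(\delta)>0$, and by \eqref{collar} that $|f|\le1$ on all of $D^+$. By \eqref{harnack}, $m\gtrsim1$, and so $\lambda\gtrsim1$.

Let $\psi=\Phi/\eps$ and $S=\psi''\cdot\psi''$. The function $S$ is holomorphic and $|S|\ls y^{-6}$. On $I$ we have $\psi'=b\psi+e$, where $e=\lambda^2\kappa/\eps$ is a real unit vector with $\psi\cdot e=0$ and $\psi\cdot e'=-1$. Hence
\begin{equation}\label{S}
S=|e'|^2-b^2-2b'=|e'|^2+\lambda^2+\frac{\lambda'^2}{\lambda^2}-\frac{2\lambda''}{\lambda}-4i\lambda' .
\end{equation}
The growth bound on $S$ bounds its boundary values, and therefore $\lambda'$, as distributions. Two test functions with the same integral differ by the derivative of a test function. Thus
\begin{equation}\label{M}
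M:=1+\int_{-3/4}^{3/4}\lambda\ \ls\ 1+\int_{-1/8}^{1/8}\lambda .
\end{equation}

Let $z_j=x_j+iy_j$, $j\ge1$, be the zeros of $f$ with $|z_j|<1/2$, listed with multiplicity. Subtract their Green functions in $D^+$ from $-\log|f|$. The remainder is nonnegative, vanishes on $I$, and is harmonic for $|z|<1/2$. Taking normal derivatives gives $\lambda=P_0+\sum_{j\ge1}P_j$, where $P_0\ge0$ and
\[
P_j=\frac{2y_j}{|x-z_j|^2}\left(1-\frac{|x-z_j|^2}{|1-xz_j|^2}\right).
\]
Since $1\ls\int_{-3/4}^{3/4}P_j\le2\pi$, there are $O(M)$ zeros. By reflection and the boundary Harnack inequality, $P_0$ extends holomorphically to $|z|<1/2$, and
\[
\sup_{|z|\le2/5}|P_0|\ls\inf_{|x|\le1/4}P_0\ls M .
\]

Put $A_j=1/(z-\bar z_j)$. The function $h=\lambda+2\sum\im A_j$ on $I$ equals $P_0-\sum2y_j|1-xz_j|^{-2}$, so it has a holomorphic extension of size $O(M)$ to $|z|\le2/5$. By \eqref{S} and $A_j'=-A_j^2$, the holomorphic function $S+8\sum A_j^2+4ih'$ is real on the real axis. It is $O(My^{-6})$, hence $O(M)$ by reflection and (A). Dropping $|e'|^2$, we obtain for $|x|\le1/4$
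\begin{equation}\label{ineq}
\lambda^2+\frac{\lambda'^2}{\lambda^2}-\frac{2\lambda''}{\lambda}+8\sum_{j\ge1}\re A_j^2\le CM .
\end{equation}

For $j\ge0$ put $\omega_j=P_j/\lambda$ and $\tau_j=-P_j'/(2P_j)$, with $\tau_0=0$ if $P_0\equiv0$. Then $\sum\omega_j=1$, $\tau_0=O(1)$ and $P_0''=O(P_0)$. For $j\ge1$ the formula for $P_j$ gives
\[
A_j=\tau_j-\tfrac i2P_j+O(|A_j|^{-1}),\qquad P_j''/P_j=6\tau_j^2-\tfrac12P_j^2+O(1).
\]
So, up to $O(M)$, the left side of \eqref{ineq} is
\[
\lambda^2\Big(\omega_0+\sum_{j\ge1}\omega_j(1-\omega_j)^2\Big)
+8\sum_{j\ge0}(1-\omega_j)\tau_j^2-4\sum_{0\le j<k}\omega_j\omega_k(\tau_j-\tau_k)^2 .
\]
The last sum is at most $2\sum\omega_j(1-\omega_j)\tau_j^2$. Consequently
\[
\lambda^2\Big(\omega_0+\sum_{j\ge1}\omega_j(1-\omega_j)^2\Big)+\sum_{j\ge1}(1-\omega_j)^2\tau_j^2\ls M .
\]
At each $x\in[-1/4,1/4]$ this shows that
\begin{equation}\label{alt}
\lambda\le C\sqrt M+2\max_{j\ge1}P_j,\qquad\text{and}\qquad |A_j|^2\ls M\ \text{ whenever }\omega_j\le\tfrac12 .
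\end{equation}

At most one $\omega_j$ exceeds $1/2$. Hence, for a small constant $c$, each such $x$ is within distance $2c/\sqrt M$ of at most one zero. So only $O(\sqrt M)$ zeros have $|x_j|\le1/4$ and $y_j\le c/\sqrt M$. All the others have $P_j\ls\sqrt M$ on $[-1/8,1/8]$. Now \eqref{M} and \eqref{alt} give $M\ls\sqrt M$, that is, $M\ls1$.

Finally, if $\lambda(0)$ is large, then by \eqref{alt} some zero has $|z_j|\ls1/\lambda(0)$. Since $\lambda\gtrsim1$, we have $\omega_j\le1/2$ at $x=x_j+C\sqrt{y_j}$ for a suitable $C$. At this point $\lambda(0)\ls1/y_j\ls|A_j|^2\ls1$.
\end{proof}

\subsection{Transformation to a Dirichlet problem}

Let $\phi\in E$. The one-form $\phi\,df-if\,{*d\phi}$ is closed. It vanishes along $I$, where $df=i\lambda f\,dx$ and ${*d\phi}=\lambda\phi\,dx$. Let $w$ be its primitive with $w=0$ on $I$. Where $\Theta>0$, define
\[
\gamma=\frac{f'}{\Theta},\qquad \rho=2|\gamma|,\qquad p=\frac{2\re(\bar fw)}{\Theta},\qquad v=\phi+p .
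\]
Thus $\rho|dz|$ is the pullback of the hyperbolic metric by $f$. Differentiation gives
\begin{equation}\label{system}
w_z=f'\phi-f\phi_z,\qquad w_{\z}=f\phi_{\z},\qquad p_z=\gamma(\bar w+\bar fv),\qquad (\log\Theta)_z=-\bar f\gamma .
\end{equation}
Applying $\p_{\z}$ to $\Theta p_z$, we find
\[
\Theta p_{z\z}=|f'|^2(\phi+v)+f\bar f'p_z+\bar ff'p_{\z}=2|f'|^2v/\Theta .
\]
The function $p$ is smooth up to $I$, because $\Theta_y=2\lambda>0$ there. On $I$ the equation $\Theta p_z=f'(\bar w+\bar fv)$ reduces to $v=0$. Hence
\begin{equation}\label{dirichlet}
\Delta v=2\rho^2v,\qquad v=0\text{ on }I .
\end{equation}
From \eqref{system} and the relations $f'=(1-|f|^2)\gamma$ and $(1-|f|^2)p=2\re(\bar fw)$ we also get
\begin{equation}\label{kernel}
v\equiv0\quad\Longrightarrow\quad w_z=-\bar f\gamma w,\quad w_{\z}=-f\bar\gamma w
\quad\Longrightarrow\quad w/\Theta\text{ is constant}.
\end{equation}

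This settles the case $\beta=0$. By \cite[Theorem 2.1]{FS1}, $u$ then maps onto an equatorial disk, and we may identify $u$ with $f$. By \eqref{dirichlet} and the maximum principle, $v\equiv0$. So $\phi=-p=\re(cf)$ for a constant $c$, and $\dim E=2$.

Suppose now that $\beta\ge2$. The boundary curves are essential and pairwise nonhomotopic in the double of $\Sigma$. By \cite[Theorem 21.1]{St}, the double carries a unique holomorphic quadratic differential whose closed trajectories decompose it into flat cylinders of height $\pi$, one in each of these homotopy classes. By uniqueness, the reflection of the double preserves each cylinder and its core circle. It acts on that circle as a rotation, and has a fixed point there because it exchanges the two halves of the double. So the core circles are the components of $\p\Sigma$.

Thus $\Sigma$ is a union of flat cylinders $\{0\le y\le\pi/2\}$, one for each boundary component, glued at $y=\pi/2$ along a graph with all valences at least three. This graph has at most $3(\beta-1)$ edges. Each edge is the midline of a rectangle $[0,\ell]\times[0,\pi]$ whose horizontal sides lie on $\p\Sigma$, and these rectangles tile $\Sigma$. If $\beta=1$, then $\Sigma$ is conformally a flat cylinder of height $\pi$, and we cut it into one such rectangle.

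The results above apply on the universal cover $\R\times[0,\pi/2)$ of each cylinder. A deck transformation multiplies $f$ and $w$ by the same constant of modulus one. So we may define, for $x\in\p\Sigma$,
\[
N(x)=\sup_{0\le y\le2a}|v(x,y)|+|w(x,a)|+\sup_{a/2\le y\le\pi/2}|\phi(x,y)| .
\]

\begin{lemma}\label{local}
If $N\le1$ on $[x_0-1,x_0+1]$, then for $|x-x_0|\le1/2$ and $0<y\le2a$,
\[
|v|\ls y,\qquad|\n v|\ls1,\qquad|\phi|+|w|+|\n\phi|+|\n w|\ls y^{-C}.
\]
\end{lemma}

\begin{proof}
We shrink the interval slightly at each step. By \eqref{collar} and the Schwarz lemma, $|f'|\le|\gamma|\ls1/y$ for $y\le4a$. For $a\le y\le3a$ both $\phi$ and $\n\phi$ are bounded, so integrating \eqref{system} upward from $y=a$ bounds $v$ there. By \eqref{dirichlet}, $|v|$ is subharmonic and vanishes at $y=0$, so $|v|\ls y$. Then $|\Delta v|\ls1/y$, and interior estimates give $|\n v|\ls1$. Substituting $\phi=v-p$ in \eqref{system}, we get
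\[
|\n p|+|\n w|\ls1+(|p|+|w|)/y .
\]
Integrating downward from $y=a$ gives the remaining bounds.
\end{proof}

\subsection{Long rectangles}

We need two Liouville theorems on the strip $\Omega=\R\times(0,\pi)$.

\begin{lemma}\label{liouville1}
There is $\eta\in(0,1/4)$ with the following property. Let $F:\Omega\to D$ be holomorphic, let $\rho=2|F'|/(1-|F|^2)$, and suppose that $\eta\le K'(x)\le\rho(x,\pi/2)+\eta$. If $v$ is locally Lipschitz on $\bar\Omega$, vanishes on $\p\Omega$, and satisfies $\Delta v=2\rho^2v$ and $v=O(e^{K(x)})$, then $v\equiv0$.
\end{lemma}

\begin{proof}
Put $r(x)=\rho(x,\pi/2)$. The Schwarz lemma gives $\rho\le1/\sin y$, so $r\le1$. Let $\mu(x)\ge1$ be the first Dirichlet eigenvalue of $-\p_y^2+2\min(\rho^2,1)$ on $\{x\}\times(0,\pi)$. There is an absolute $\eta_0>0$ such that $r(x_0)\ge1/2$ implies $\mu\ge1+\eta_0$ on $[x_0-1,x_0]$. To see this, normalize $x_0=0$ and $F(i\pi/2)=0$. The maps in question then form a compact family, and for each of them $\rho$ has isolated zeros, so that $\mu>1$.

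Let $J(x)^2=\int_0^\pi v^2\,dy$. Then $(J^2)''=2\int(|\n v|^2+2\rho^2v^2)\,dy$. So $J^2$ is convex, and since it tends to zero at $-\infty$ it is nondecreasing. If $v\not\equiv0$, analyticity gives $J>0$ everywhere. The Cauchy--Schwarz inequality then gives $J''\ge\mu J$. Thus $\zeta=J'/J\ge0$ satisfies $\zeta'\ge\mu-\zeta^2$ on $\R$. Comparison with $\tanh(x-x_1)$, as $x_1\to-\infty$, shows that $\zeta\ge1$. It follows that $\zeta\ge1+2\eta$ wherever $r\ge1/2$, if $\eta$ is small in terms of $\eta_0$. Hence $\zeta\ge r+2\eta\ge K'+\eta$ everywhere, contradicting $J=O(e^K)$.
\end{proof}

\begin{lemma}\label{liouville2}
For each $\Lambda$ there is $k>0$ with the following property. Let $\phi$ be harmonic in $\Omega$ and continuous on $\bar\Omega$, with $\p_\nu\phi=\lambda\phi$ weakly on $\p\Omega$ and $|\lambda|\le\Lambda$. If $\phi=O(e^{kx})$, then $\phi\equiv0$.
\end{lemma}

\begin{proof}
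Take $k\in\mathbb N+\frac12$ and put $M=\sup e^{-kx}|\phi|$. The coefficients $c_j(x)=\int_0^\pi\phi\cos jy\,dy$ satisfy $|c_j''-j^2c_j|\le2\Lambda Me^{kx}$. No nonzero solution of $c''=j^2c$ is $O(e^{kx})$ on $\R$. Hence $c_j$ is the convolution of $c_j''-j^2c_j$ with $-e^{-j|x|}/(2j)$ if $j>k$, and with $j^{-1}\sinh(jx_+)$ if $j<k$ (read as $x_+$ if $j=0$). This gives $|c_j|\le2\Lambda Me^{kx}/|k^2-j^2|$. Summing the cosine series, we get $M\le C\Lambda Mk^{-1}\log k$. So $M=0$ if $k$ is large.
\end{proof}

Let $\mathcal T_R$ be the set of points of $\p\Sigma$ within flat distance $R$, along $\p\Sigma$, of a corner of one of the rectangles. Put $\|\phi\|_R=\sup_{\mathcal T_R}N$.

\begin{lemma}\label{strip}
There are absolute constants $R\ge2$ and $C$ such that $\|\phi\|_{R+1}\le C\|\phi\|_R$ for all $\phi\in E$.
\end{lemma}

\begin{proof}
Consider one rectangle $[0,\ell]\times[0,\pi]$. We use superscripts $-$ and $+$ for the objects constructed from its lower and upper sides, all written in the coordinate $z$ of the rectangle. Put $\mathcal N=N^-+N^+$, and let $[x_-,x_+]\subset[1,\ell-1]$. We prove two claims.

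\smallskip
\emph{Claim 1. Define $K$ by $K'=\eta+\min\{1,|\p_x\log\theta(x,\pi/2)|\}$. There are absolute $\delta,L>0$ such that, if $|q|\le\delta$ on $[x_-,x_+]\times[0,\pi]$, then $e^{-K}\mathcal N$ attains its maximum over $[x_-,x_+]$ within distance $L$ of an endpoint.}

\smallskip
Otherwise, after translating and normalizing, we have a sequence of examples with $q_i\to0$ uniformly, $K_i(0)=0$, $\mathcal N_i(0)=1$, and $\mathcal N_i\le e^{K_i}$ on intervals exhausting $\R$. We pass to subsequences freely. Only scalar quantities will be required to converge, so $n$ may depend on $i$.

Apply Lemma \ref{compare} through conformal maps of $D^+$ into long rectangles. It shows that $\Theta_i^\pm/\theta_i\to1$ locally uniformly in $\Omega$. Let $z_0$ be the point $(0,\pi/2)$. By \eqref{harnack}, $\theta_i/\theta_i(z_0)\to\vartheta>0$ in $C^1_{\rm loc}(\Omega)$. Rotate $f_i^\pm$ so that $f_i^\pm(z_0)\ge0$. These numbers have a common limit $f_0\in[0,1]$. By the Schwarz lemma the functions $(f_i^\pm-f_i^\pm(z_0))/\theta_i(z_0)$ converge to holomorphic functions $g^\pm$, and
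\[
\vartheta=1-2f_0\re g^\pm-(1-f_0^2)|g^\pm|^2 .
\]
If $f_0=1$, then $g^+$ and $g^-$ have the same real part. If $f_0<1$, then the functions $f_0+(1-f_0^2)g^\pm$ have the same modulus. In either case $g^+=g^-=:g$, after a further rotation when $f_0=0$.

The coefficients of \eqref{system} for the two sides therefore have the same limits $f=f_0+(1-f_0^2)g$ and $\gamma=g'/\vartheta$, with $(\log\vartheta)_z=-\bar f\gamma$. Composing $f_i^-$ with automorphisms of $D$ shows that $\rho=2|\gamma|$ has the form required in Lemma \ref{liouville1}. On the midline $|\p_x\log\vartheta|\le\rho\le1$. So $K_i\to K$ with $K'=\eta+|\p_x\log\vartheta(x,\pi/2)|$, and
\begin{equation}\label{decay}
e^{K(x)}\,\vartheta(x,\pi/2)^{\pm1}\le e^{\eta x}\qquad\text{for }x\le0 .
\end{equation}

By Lemma \ref{local} and \eqref{system}, the functions $\phi_i,w_i^\pm,p_i^\pm$ converge locally uniformly in $\Omega$ to solutions of the limiting system. These solutions are $O(e^K)$ for $a\le y\le\pi-a$. By \eqref{system}, $w^+-w^-$ is constant, and letting $x\to-\infty$ shows that it is zero. Then $\vartheta(p^+-p^-)$ is constant, and it is zero by \eqref{decay}. We may now drop the superscripts.

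By Lemma \ref{local}, applied on both sides, $v$ satisfies the hypotheses of Lemma \ref{liouville1}. So $v\equiv0$. As in \eqref{kernel}, $w/\vartheta$ is constant, and it is zero by \eqref{decay}. Then $p=-\phi$ is constant, hence zero. Since $|v_i^\pm|$ is locally bounded by a fixed multiple of the distance to the corresponding side, we conclude that $\mathcal N_i(0)\to0$. This contradiction proves Claim 1, and we now fix $\delta$.

\smallskip
\emph{Claim 2. There are absolute $k,L>0$ such that, if $|q|\ge\delta/4$ on $[x_-,x_+]\times[0,\pi]$, then the conclusion of Claim 1 holds with $K=kx$.}

\smallskip
Lemma \ref{density} gives $\lambda\le\Lambda$ on both sides. Take $k$ from Lemma \ref{liouville2}, and consider a sequence of counterexamples normalized as before. By Lemma \ref{local}, $|\phi_i|\ls e^{kx}(\sin y)^{-C}$. So $e^{-kx}\phi_i$ is bounded in $L^\sigma$ on unit squares, for some small $\sigma>0$. For a Robin condition with bounded coefficient, the standard local estimate bounds the $C^{1/2}$ norm of a harmonic function up to the boundary by its $L^\sigma$ norm, for any $\sigma>0$. Passing to a weak-$*$ limit of $\lambda_i$ and using Lemma \ref{liouville2}, we get $\phi_i\to0$ in $C^{1/4}_{\rm loc}(\bar\Omega)$.

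Near the lower side this gives $|\n\phi_i|\le o(1)y^{-3/4}$, locally uniformly in $x$. Also $|f_i'|\ls1$, by (B) applied to $\log(|f_i'|/\Lambda)$. Integrating \eqref{system} from $y=0$ shows that $w_i\to0$. Since $|q_i|\ge\delta/4$, \eqref{harnack} and \eqref{collar} bound $\Theta_i$ below on compact subsets of $\{0<y\le2a\}$. Hence $v_i\to0$ on these sets, while $|v_i|\ls y$. The same holds at the upper side, so again $\mathcal N_i(0)\to0$. This proves Claim 2.

\smallskip
The function $q$ is real on both horizontal sides, so by reflection it extends to a holomorphic function of period $2\pi i$. It is bounded by an absolute constant for $1\le x\le\ell-1$. Its Fourier expansion gives a constant $q_0$ and an absolute $R_0\ge2$ such that $|q-q_0|\le\delta/4$ for $R_0\le x\le\ell-R_0$.

Put $R=R_0+L$, with $L$ valid for both claims. If $\ell\le2R$, both sides of the rectangle lie in $\mathcal T_R$. Otherwise Claim 1 or Claim 2 applies to $[R_0,\ell-R_0]$, according as $|q_0|\le\delta/2$ or not. In both cases $K$ is increasing with bounded slope. So for $R\le x\le R+1$,
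\[
\mathcal N(x)\le2e^{K(x)-K(R_0)}\|\phi\|_R\ls\|\phi\|_R .
\]
Rotating the rectangle by $\pi$ gives the same bound at its other end.
\end{proof}

\subsection{Counting dimensions}

\begin{proof}[Proof of Theorem \ref{mult}]
We may assume $\beta\ge1$. Let $R$ be as in Lemma \ref{strip}, and let $P\subset\Sigma$ be the union of the segments $\{x\}\times[a/2,\pi/2]$ with $x\in\mathcal T_R$. The boundary of $P$ consists of $\mathcal T_R\times\{a/2\}$ and two vertical segments in each rectangle with $\ell>2R$. Consider
\[
v\ \text{ on }\mathcal T_R\times[0,2a],\qquad w\ \text{ on }\mathcal T_R\times\{a\},\qquad\phi\ \text{ on }\p P .
\]
By Lemma \ref{local} and interior estimates for harmonic functions, their gradients on these sets are $O(\|\phi\|_{R+1})$. Each of the sets has an $\eps$-net, in its path metric, with $O(\beta\eps^{-2})$ points.

Require the three functions to vanish on the respective nets. These are $O(\beta\eps^{-2})$ linear conditions on $\phi\in E$. By the maximum principle on $P$ and Lemma \ref{strip}, they imply
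\[
\|\phi\|_R\ls\eps\|\phi\|_{R+1}\ls\eps\|\phi\|_R .
\]
For a small absolute $\eps$ it follows that $\phi=0$ on $P$, and hence on $\Sigma$. Therefore $\dim E\le C\beta$.
\end{proof}

\begin{corollary}
Suppose that a smooth metric on $\Sigma$ maximizes the product of the $k$-th Steklov eigenvalue $\sigma_k$ and the boundary length, for some $k\ge1$. Then the multiplicity of $\sigma_k$ is at most $2+C\beta$, independently of $k$.
\end{corollary}

\begin{proof}
By \cite{FS3}, such a metric admits a free boundary branched minimal immersion by $\sigma_k$-eigenfunctions. For this map $\lambda=\sigma_k$, so $E$ is the $\sigma_k$-eigenspace.
\end{proof}

\section{Examples spanning many dimensions}

The following construction is in the spirit of the equivariant methods of \cite{KKMS} and \cite{CFS}. The stabilization of the target follows an idea of Karpukhin and Stern \cite{KS}. Large irreducible representations were used to force high multiplicity in \cite{CC}.

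\begin{theorem}
For each prime $p\ge5$ there is a free boundary branched minimal immersion of an orientable surface with $\beta=\frac12(p-1)(p-2)$ whose image spans at least $p-1>\sqrt{2\beta}$ dimensions.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the group of invertible affine maps of $\mathbb F_p$. Let $V$ be the space of real functions on $\mathbb F_p$ with mean zero. Since $\Gamma$ is doubly transitive, $V$ is irreducible of dimension $p-1$. The group is generated by $\gamma_1(t)=gt$, where $g$ is a primitive root, and $\gamma_2(t)=1-t$. Each of $\gamma_1$, $\gamma_2$ and $\gamma_1\gamma_2$ fixes a point of $\mathbb F_p$, and hence a unit vector of $V$.

For $0<s<1$ let $\Sigma_s$ be the $\Gamma$-cover of $\bar D$ branched over $\pm s$, with monodromies $\gamma_1$ and $\gamma_2$. By the Riemann--Hurwitz formula it has the stated Betti number. Let $e_k(s)$ be the least Dirichlet energy of an equivariant $H^1$ map $u:\Sigma_s\to V^k$ with $|u|=1$ on the boundary. A minimizer exists by the direct method, and it is nonconstant since $V$ has no invariant vector. It is harmonic. As $\Gamma$ acts freely near the boundary, it is locally minimizing there, so it is smooth up to the boundary (see \cite{Sc}) and $\p_\nu u=\lambda u$ with $\lambda>0$.

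We first show that $e_k(s)$ is independent of $k$ for large $k$, locally uniformly in $s$. Let $\mathcal E(r)$ be the energy of a minimizer on a boundary half disk of radius $r$. Replace its values on the diameter by a shortest great circle arc, and extend harmonically. This gives $\mathcal E(r)\ls r\mathcal E'(r)$, and so $\mathcal E(r)\ls r^{2\alpha}$, with constants independent of $k$. Testing the equation with $u$ times a cutoff function gives $\int_{-r}^r\lambda\ls r^\alpha$. The trace inequality for measures with this growth \cite[\S1.4]{Ma} says that
\[
\int_{-r}^r\phi^2\lambda\,dx\ls r^\alpha\int_{2rD^+}|\n\phi|^2
\]
whenever $\phi$ has mean zero on $2rD^+$. Cover the boundary with bounded overlap by such intervals, with $r$ small and fixed. A coordinate function $\phi$ satisfies $\int|\n\phi|^2=\int_{\p\Sigma_s}\lambda\phi^2$, so it vanishes if all these means vanish. Hence the span of $u$ has dimension at most some $k_0$ independent of $k$. This span is $\Gamma$-invariant, so it embeds isometrically and equivariantly in $V^{k_0}$. Therefore $e(s):=\inf_ke_k(s)=e_{k_0}(s)>0$.

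Next, $e(s)\to0$ at both ends of $(0,1)$. As $s\to0$, use a unit vector fixed by the boundary monodromy $\gamma_1\gamma_2$, multiplied by a logarithmic cutoff which vanishes for $|z|\le2s$. As $s\to1$, regard the disk as a strip in which the two branch points are far apart. Use unit vectors fixed by $\gamma_1$ and $\gamma_2$ on the two end portions containing these points, and rotate slowly from one to the other in between. In both cases the energy tends to zero.

We identify nearby surfaces $\Sigma_s$ by lifting diffeomorphisms of the disk which are translations near the branch points and the identity near the boundary. The energies then form a smooth family of equivalent quadratic forms $\mathcal D_s$. In particular $e$ is continuous, and it has a maximum at some $s_0\in(0,1)$. For $s$ near $s_0$, minimizers $u_s$ with values in $V^{k_0}$ satisfy
\[
\mathcal D_s(u_s)=e(s)\le e(s_0)\le\mathcal D_{s_0}(u_s).
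\]
As $s\to s_0$ from either side they form minimizing sequences for $\mathcal D_{s_0}$, so they subconverge strongly in $H^1$. We obtain minimizers $u_\pm$ at $s_0$ with $\dot{\mathcal D}(u_-)\ge0\ge\dot{\mathcal D}(u_+)$, where the dot denotes the $s$-derivative at $s_0$. For a suitable $t$, the map $u=(\cos t\,u_-,\sin t\,u_+)$ is a minimizer with $\dot{\mathcal D}(u)=0$.

The Hopf differential $u_z\cdot u_z\,dz^2$ is holomorphic, $\Gamma$-invariant and real on the boundary. It descends to the disk with at most simple poles at $\pm s_0$. By reflection it equals
\[
\frac{c\,dz^2}{(z^2-s_0^2)(1-s_0^2z^2)},\qquad c\in\R .
\]
By the first variation formula and Stokes' theorem, $\dot{\mathcal D}(u)$ is a nonzero multiple of the difference of the residues of this coefficient at $s_0$ and $-s_0$. That difference is $c/(s_0(1-s_0^4))$. So $c=0$, and $u$ is a free boundary branched minimal immersion. Its span is a nonzero invariant subspace of $V^{2k_0}$, and therefore has dimension at least $p-1$.
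\end{proof}

\end{document}
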